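\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\bd}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\Sh}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Hilbert's fourth problem on closed manifolds]{Hilbert's fourth problem for closed convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

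\begin{document}

\begin{abstract}
We determine all continuous metrics with straight geodesics on every closed indecomposable convex projective manifold of dimension at least three. The domain need not be strictly convex, and the metric need not be Finsler or symmetric. In rank one, which includes the Benoist 3-manifolds, the metric is a combination of the two Funk metrics and a closed term. In higher rank it is a linear form in the Cartan projection plus a closed term. Consequently the Hilbert metric is the only symmetric solution, up to scale, except on the cones of positive definite matrices of size at least four.
\end{abstract}

\maketitle

\section{Introduction}

In 1895, Hilbert used the cross-ratio to give every properly convex domain $\Om\subset\R\mathbb P^n$ a metric $d_\Om$ in which straight segments are shortest paths. His fourth problem asks for all metrics with this property, and on a domain there is an infinite-dimensional supply of them. Hilbert's own solution is projectively invariant, so it descends to each closed quotient $M=\Om/\Gam$. The ergodic theory of these manifolds, begun by Benoist for strictly convex domains \cite{Ben1} and by Bray for the nonstrictly convex Benoist 3-manifolds \cite{Bray}, rests on this choice of metric. It fixes the speed of the geodesic flow, and with it the Patterson--Sullivan density and the Bowen--Margulis measure. We ask whether any other choice was possible.

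A \emph{projective metric} on $\Om$ is a continuous function $d\colon\Om\times\Om\to[0,\infty)$ such that $d(x,z)\le d(x,y)+d(y,z)$, with equality whenever $y$ lies on the segment $[xz]$. We allow $d$ to be asymmetric and to vanish off the diagonal. A discrete group $\Gam$ of projective transformations \emph{divides} $\Om$ if it preserves $\Om$ with compact quotient. The domain is \emph{indecomposable} if the cone $C\subset V=\R^{n+1}$ over it is not a direct sum of two cones.

\begin{theorem}\label{thm:main}
Let $\Gam$ divide an indecomposable properly convex domain $\Om$ of dimension $n\ge3$. Then every symmetric $\Gam$-invariant projective metric on $\Om$ is a constant multiple of the Hilbert metric, unless $C$ is the cone of positive definite real, complex or quaternionic matrices of size $r\ge4$.
\end{theorem}

In particular this holds for every Benoist 3-manifold. Theorem \ref{thm:main} follows from a complete classification, which also covers the exceptions. Lift each $x\in\Om$ to the vector $\hat x\in C$ at which Vinberg's characteristic function equals one. The two \emph{Funk metrics} are
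\[
D^+(x,y)=\log\sup_{f\in C^*}\frac{f(\hat x)}{f(\hat y)},\qquad D^-(x,y)=D^+(y,x).
\]
They are $\Gam$-invariant projective Finsler metrics, and $D^++D^-=2d_\Om$. A \emph{closed term} is a function $P(y)-P(x)$ with $P$ continuous on $\Om$. We say that an indecomposable $\Om$ has \emph{higher rank} if it is a symmetric space of real rank at least two, and \emph{rank one} otherwise.

\begin{theorem}\label{thm:rankone}
Let $\Gam$ divide a rank one domain $\Om$ of dimension $n\ge3$. Every $\Gam$-invariant projective metric is the sum of $aD^++bD^-$ and a closed term, for some $a,b\ge0$.
\end{theorem}

In higher rank, $C$ consists of the positive definite Hermitian matrices of size $r\ge3$ over $\R$, $\mathbb C$ or $\mathbb H$, or of size $r=3$ over the octonions \cite{FK}. Let $\lambda_1\ge\dots\ge\lambda_r$ be the eigenvalues of $\hat x$ relative to $\hat y$, and put $D_k(x,y)=\log(\lambda_1\cdots\lambda_k)$. These are the fundamental weights of the Cartan projection, so they satisfy the triangle inequality. Simultaneous diagonalization shows that they are additive along segments.

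\begin{theorem}\label{thm:higher}
Let $\Gam$ divide a higher rank domain $\Om$. Every $\Gam$-invariant projective metric is the sum of $c_1D_1+\dots+c_{r-1}D_{r-1}$ and a closed term, for some $c_k\ge0$.
\end{theorem}

Symmetrizing gives Theorem \ref{thm:main}, because closed terms are antisymmetric, $D_k(y,x)=D_{r-k}(x,y)$, and $D_1=D^+$. In higher rank the symmetric solutions form a cone of dimension $\lfloor r/2\rfloor$.

Neither hypothesis can be dropped. When $n=2$, every nonatomic geodesic current of full support defines a projective metric by the Crofton formula. When $\Om$ is decomposable, the Hilbert metrics of the factors give further solutions, and on a simplex so does $\sum_{i<j}|\log (x_iy_j/x_jy_i)|$.

\subsubsection*{Historical remarks}
The local problem was studied by Hamel and Funk, and was solved for symmetric metrics by the integral geometric method of Busemann and Pogorelov \cite{Bus,Pog}. We use \'Alvarez Paiva's description of smooth solutions by closed 2-forms on the space of lines \cite{AP}.

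The closest earlier work known to us is that of \'Alvarez Paiva and Barbosa Gomes \cite{APBG}. They show that a $C^2$ Finsler metric with straight geodesics on a compact Euclidean space form is a flat metric plus a closed 1-form. Mo and Shen prove a rigidity theorem for smooth projectively flat metrics of negative curvature on closed manifolds \cite{MS}. Such smoothness hypotheses exclude the Hilbert metric itself unless $\Om$ is an ellipsoid, so we argue with measures.

From Bray's work \cite{Bray} we take the scheme of Busemann functions at smooth points, Sullivan's Shadow Lemma \cite{Sul}, and the Hopf argument. Section \ref{sec:drift} adapts Ratner's shearing argument \cite{Rat}, in the form with conditional measures used by Benoist--Quint and Eskin--Mirzakhani \cite{BQ,EM}. We have no group action on the phase space and no uniform hyperbolicity. The hyperplanes along which we shear come from Alberti's rank one theorem \cite{Alb}. Our lemma on cones is modeled on the isolation of codimension one simplices due to Benoist and Bobb \cite{Ben4,Bobb}.

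\subsubsection*{Structure of the paper}
Sections \ref{sec:prelim} and \ref{sec:asymptotic} concern the geometry of $\Om$ alone. In Section \ref{sec:tensor} we attach to a projective metric a matrix-valued measure on lines, and split it according to whether the backward endpoint is distributed absolutely continuously or singularly. Section \ref{sec:drift} determines the conditional measures of the singular part. In Section \ref{sec:unique} we identify the singular part with $D^-$ and the rest with $D^+$, which proves Theorem \ref{thm:rankone}. Section \ref{sec:higher} proves Theorem \ref{thm:higher}.

\section{Preliminaries}\label{sec:prelim}

Put $m=n-1$. We use the same letter for a projective subspace and its linear span, and often for a point of $\overline\Om$ and a vector of $\overline C$ above it. A \emph{line} is an oriented projective line meeting $\Om$. Its backward and forward endpoints are denoted $\eta$ and $\xi$. Hilbert balls are written $B(z,R)$, and $\HH^k$ is Hausdorff measure.

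We use Benz\'ecri's theorem that the projective group acts properly on pointed properly convex domains \cite{Bz}. Thus a sequence of such domains has at most one limit up to projective equivalence.

\subsection{Boundary points}
A point of $\bd\Om$ is \emph{smooth} if it has only one supporting hyperplane. It is \emph{strongly extremal} if it lies on no nontrivial segment of $\bd\Om$. A line is \emph{regular} if no boundary point is joined to both of its endpoints by segments in $\bd\Om$. Regularity is an open condition, and it holds if one endpoint is strongly extremal.

\begin{theorem}\label{thm:known}
Let $\Gam$ divide a rank one domain $\Om$.
\begin{enumerate}[(a)]
\item Some element of $\Gam$ acts on $\bd\Om$ with north-south dynamics, and its two fixed points are smooth and strongly extremal \cite[Theorem 1.4]{Zim}, \cite[\S6]{Isl}.
\item The action of $\Gam$ on $\bd\Om$ is minimal \cite{Bl}.
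\item Either $\Om$ is an ellipsoid or $\Gam$ is Zariski dense \cite{Ben2}. In both cases $\Gam$ acts irreducibly on $\Lambda^2V$.
\end{enumerate}
\end{theorem}

Hence smooth strongly extremal points are dense in $\bd\Om$. The same is true for the dual domain $\Om^*$, which is also divisible and of rank one.

\subsection{The chart at a smooth point}\label{sec:chart}
For $z\in C$, let $|\cdot|_z$ denote the norm on $V$ with unit ball $\{v:z\pm v\in\overline C\}$, and also its dual norm.

Let $\eta$ be smooth, with supporting functional $f$. In the affine chart $\{f=1\}$, with $\eta$ as vertical direction, $\Om$ is the epigraph of a convex function defined on all of $\R^m$. Write $z=\xi+h(z)\eta$ with $\xi$ on the graph, and let
\[
\M(z)=\{v\in\ker f:|v|_z\le1\}
\]
be the Macbeath region of $z$. The following facts are immediate from convexity.
\begin{itemize}
\item Upward translation does not increase Hilbert distances.
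\item The height $h(z)$ and the set $\M(z)$ change by bounded factors when $z$ moves a bounded distance.
\item The sets $\M(\xi+h\eta)$ are increasing and concave in $h$, and they exhaust $\ker f$. In particular any two rays ending at $\eta$ are asymptotic, after a shift of time.
\end{itemize}

\subsection{Mixed measures}
We write $\mathsf D$ for the mixed discriminant, $\mathsf V$ for mixed volume, and $\mathsf S$ for the mixed area measure \cite{Sch}. For convex functions $u,g$ on a ball $2B\subset\R^m$, the mixed Monge--Amp\`ere measure $\mathsf D(\Hess u,\Hess g,\dots,\Hess g)$ is weakly continuous under uniform convergence. It satisfies the Chern--Levine--Nirenberg estimate
\begin{equation}\label{eq:CLN}
\int_B\mathsf D(\Hess u,\Hess g,\dots,\Hess g)\le C_B\sup_{2B}|g|^{m-1}\int_{2B}\tr\Hess u .
\end{equation}

\subsection{Standing assumptions}
Passing to a subgroup of finite index, we assume that $\Gam<\mathrm{SL}(V)$ is torsion-free and preserves $C$. Always $m\ge2$, and $\Om$ has rank one until Section \ref{sec:higher}. A $\Gam$-invariant Radon measure on lines, multiplied by Hilbert length, is a finite flow-invariant measure on $T^1M$. The theorems of Poincar\'e and Birkhoff will be applied to measures on lines in this way.

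\section{Asymptotic geometry}\label{sec:asymptotic}

\subsection{Typical boundary points}

\begin{lemma}\label{lem:recurrent}
Suppose that a ray ending at $\eta$ accumulates in $T^1M$ on a regular line. Then $\eta$ is smooth and strongly extremal.
\end{lemma}

\begin{proof}
Take $x_j\to\eta$ on the ray $[o\eta)$ and $\gam_j\in\Gam$ such that $\gam_jx_j$ converges in $\Om$ and $\gam_j[o\eta]$ converges to a regular line $\ell$.

Suppose $\eta$ lies on a nontrivial maximal boundary segment, and let $z\ne\eta$ be an endpoint of that segment. Since $z$ is not in the open face of $\eta$, the distance from $x_j$ to $[oz)$ tends to infinity. So both $\gam_j[oz]$ and $\gam_j[z\eta]$ subconverge to boundary segments, contradicting the regularity of $\ell$.

If $\eta$ is not smooth, it is a corner of some plane section through $o$. Homotheties centered at $\eta$ show that this section, pointed at $x_j$, converges to a triangle with vertex $\eta$. Thus $\ell$ joins a vertex of a properly embedded triangle to the opposite side, and again is not regular.
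\end{proof}

\begin{proposition}\label{prop:typical}
Lebesgue almost every point of $\bd\Om$ is strongly extremal. The nonsmooth points form an $\HH^{m-1}$-null set.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the compact Lipschitz $m$-manifold of pairs $(\eta,f)$ formed by a boundary point and a supporting hyperplane. For two such pairs $(\eta,f)$ and $(\xi,g)$ whose points span a line meeting $\Om$, put
\[
\Theta=d_1d_2\log\big(f(\xi)g(\eta)\big).
\]
This 2-form is projectively invariant, so $|\Theta^m|$ on $\mathcal N\times\mathcal N$ projects to a $\Gam$-invariant Radon measure on lines. We claim that for almost every $(\eta,f)$, the conditional measure on the second factor charges regular lines.

Use the chart $\{f=1\}$ with $\eta$ vertical. The tangent plane to $\mathcal N$ at $(\eta,f)$ is an $m$-plane $\Pi$ of pairs $(e,\beta)\in\R^m\times\R^m$, recording the variations of $\eta$ and of $f$. Since $(f_1-f_2)(\eta_1-\eta_2)\le0$ on $\mathcal N$, we have $\beta\cdot e\le0$ on $\Pi$. Describe $(\xi,g)$ by its horizontal position $x$ and its slope $p$. The conditional density is then a constant times the Jacobian of the linear map
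\[
\Phi(x,p)=\big((e,\beta)\mapsto\beta\cdot x-p\cdot e\big)\in\Pi^*,
\]
restricted to the graph of the subdifferential of the convex function defining $\Om$. In signature $(m,m)$ the orthogonal complement of a nonpositive $m$-plane is nonnegative, so $p\cdot x\le0$ on $\ker\Phi$.

Let $(x_0,p_0)$ correspond to a smooth strongly extremal point other than $\eta$. Then $(p-p_0)\cdot(x-x_0)>0$ at all other points of the graph, so $(x_0,p_0)$ is alone in its fiber of $\Phi$. Moreover $\Phi$ is a limit of linear maps with negative definite kernel, and these are injective on the graph by monotonicity. So $\Phi$ has local degree $\pm1$ at $(x_0,p_0)$. By the area formula every neighborhood of $(x_0,p_0)$ has positive conditional measure, which proves the claim.

By recurrence and Lemma \ref{lem:recurrent}, $\eta$ is smooth and strongly extremal for $\HH^m$-almost every $(\eta,f)$. The projection $\mathcal N\to\bd\Om$ is Lipschitz and onto, which gives the first statement. Its fibers over nonsmooth points have positive length, so Eilenberg's coarea inequality gives the second.
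\end{proof}

\subsection{Conical sections}
A hyperplane $H$ meeting $\Om$ is \emph{conical} if $\overline C\cap H=\R_{\ge0}z\oplus S$ for a vector $z$, the apex, and a cone $S$, the base.

\begin{proposition}\label{prop:cones}
There are only countably many conical hyperplanes.
\end{proposition}

\begin{proof}
Let $E$ be the span of $S$. We first show that each of $z$ and $E$ determines the other.

Let $N\subset\overline{C^*}$ be the set of functionals vanishing at $z$. By Hahn--Banach, $N$ restricts onto the dual cone of $S$. It does not span $z^\perp$, since $\Om^*$ has no face of codimension one. So $\Pi=N^\perp$ is a 2-plane depending only on $z$, with $V=\Pi\oplus E$ and $\overline C\subset\Pi+S$. Every point of $\overline C\cap(\Pi+\bd S)$ is joined to $z$ by a boundary segment. Since strongly extremal points are dense,
\begin{equation}\label{eq:noopen}
\overline C\text{ contains no nonempty open subset of }\Pi+\bd S.
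\end{equation}
In particular $\Pi\cap\overline C=\R_{\ge0}z$, so $z$ is extremal in $\overline\Om$.

Another conical section with apex $z$ has base $\{y+Ty:y\in S\}$ for a linear map $T\colon E\to\Pi$. If it lies in a different hyperplane, then $Ty\notin\R z$ for $y$ in a nonempty open subset of $\bd S$. The points $y+sTy+tz$ with $0<s<1$ and $t>0$ then contradict \eqref{eq:noopen}. Within one section the apex determines the base, so $z$ determines $E$.

By Proposition \ref{prop:typical}, the interior points of $S$ have a unique supporting functional $f$. Let $v$ span $\Pi\cap\ker f$. Then $\overline{C^*}\cap v^\perp=\R_{\ge0}f\oplus N$ is a conical section of $\Om^*$. Applying the previous paragraph to $\Om^*$, we see that $f$ determines $N$. Thus $E$ determines $f$, $N$, $\Pi$, and finally $z$.

For $x\in C$, define the gap at $x$ between two subspaces to be the Hausdorff distance between their unit balls for $|\cdot|_x$. Let $y\in\bd C$ have a face spanning $E_y$, and put $x=y+\ep x_0$ with $x_0\in C$. As $\ep\to0$, the unit ball of $|\cdot|_x$ decreases to a neighborhood of zero in $E_y$. Hence a subspace of the same dimension whose gap from $E_y$ stays at most $1/4$ along this ray equals $E_y$.

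If there were uncountably many conical hyperplanes, some pair $(z,E)$ would be a limit of distinct pairs $(z_j,E_j)$. Let $\ell$ be a line from an interior point $y$ of $S$ to $z$. The face of $y$ spans $E$, since $\Om$ has no face of codimension one. Start at a fixed point of $\ell$ and move toward $y$. Because $E_j\ne E$, there is a first point $x_j$ at which the larger of the two gaps between $(z_j,E_j)$ and $(z,E)$ equals $1/4$, and $x_j\to y$.

Move $x_j$ into a compact set by $\Gam$ and pass to a limit. The limiting sections are still conical, since the projections onto apex and base are positive and hence bounded. We obtain two distinct pairs whose gaps are at most $1/4$ along a whole ray ending at the apex of one of them. They therefore have the same apex, which is impossible.
\end{proof}

\section{The Crofton tensor}\label{sec:tensor}

\subsection{Definition and properties}
Let $(t,x)\in\R\times\R^m$ be affine coordinates on a chart containing $\overline\Om$. The lines $x=a+tb$, oriented by increasing $t$, have coordinates $(a,b)$.

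\begin{lemma}\label{lem:tensor}
Each projective metric $d$ determines, linearly and equivariantly, a closed current $\omega=\sum A_{ij}\,db_i\wedge da_j$ on the space of lines. Here $A$ is a Radon measure with values in positive semidefinite symmetric matrices. Two projective metrics with the same $A$ differ by a closed term. A real linear combination of projective metrics whose $A$ is positive semidefinite satisfies the triangle inequality.
\end{lemma}

\begin{proof}
Suppose first that $d$ is smooth off the diagonal. By additivity, $F(y,v)=\bd_yd(x,y)v$ does not depend on $x$ when $v$ points away from $x$, and $d$ is the integral of $F$ along segments. The triangle inequality gives $\bd_yd(x,y)w\le F(y,w)$ for all $w$. So $F$ is convex in $v$, and
\begin{equation}\label{eq:first}
\bd_yd(x,y)=\bd_vF(y,y-x),\qquad \bd_xd(x,y)=-\bd_vF(x,y-x).
\end{equation}
It follows that the exterior derivative of the 1-form $\bd_vF\cdot dx$ descends to a 2-form $\omega$ on lines, whose pullback to pairs of points is the mixed differential of $d$. Put $L(t,x,b)=F((t,x),(1,b))$. Taking the two points on two level sets of $t$ gives the stated form of $\omega$, with
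\begin{equation}\label{eq:A}
A(a,b)=\Hess_bL(t,x,b)\big|_{x=a+tb}\quad\text{for every }t.
\end{equation}
These identities are linear in $d$, so they hold for linear combinations. If $A=0$, then $F$ is a closed 1-form. If $A\ge0$, then $F$ is convex, and integrating \eqref{eq:first} gives the triangle inequality.

In general, average $d$ against a smooth bump function near the identity of the projective group. That group is transitive on pairs of distinct points, so on compact convex subsets of $\Om$ we obtain smooth projective metrics converging uniformly to $d$. Their mixed differentials converge as distributions, and positivity makes the limit a measure. All the assertions pass to the limit.
\end{proof}

We call $A$ the \emph{Crofton tensor} of $d$, and write $A^\pm$ for the tensors of $D^\pm$. From now on $d$ is $\Gam$-invariant.

\subsection{Busemann functions and the singular part}
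Near a given line, write the backward part of $\bd\Om$ as the graph $t=\zeta(y)$ of a convex function. The line leaving $\eta=(\zeta(y),y)$ with slope $b$ has coordinates $(y,b)$. At smooth points put $J=1-b\cdot\nabla\zeta(y)>0$. This is the Jacobian of $y\mapsto a$, and it is also the value of $f$ on the direction $(1,b)$. Any compact set of lines leaving a smooth point lies in one such chart.

The images of $\tr A$ under the backward endpoint map define a $\Gam$-invariant measure class $\nu$ on $\bd\Om$. Let $\nu_s$ be its singular part with respect to Lebesgue measure, and let $A_s$ be the part of $A$ lying over $\nu_s$.

\begin{proposition}\label{prop:structure}
The measure $\nu$ is carried by smooth points, and the following hold.
\begin{enumerate}[(a)]
\item There are convex functions $u_y(b)$ such that $A=J\int\Hess u_y\,d\nu(y)$.
\item Every set of $\sigma$-finite $\HH^{m-1}$-measure is $\nu$-null.
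\item For $\nu_s$-almost every $\eta$ there is a functional $\phi\notin\R f$ with $\phi(\eta)=0$ and the following property. Extend $u_y$ homogeneously to the inward directions at $\eta$ and restrict it to $\{f=1\}$. Up to an affine function, the result depends only on $s=\phi/f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t$ and a cutoff function $\chi(b)\ge0$. Since $\omega$ is closed, the image of $\chi A$ under $(a,b)\mapsto a+tb$ is curl-free. It is therefore locally the Hessian of a convex function, and gives mass $O(\rho^{m-1})$ to balls of radius $\rho$. Taking $t=\zeta(y)$ shows that $\nu\ll\HH^{m-1}$. By Proposition \ref{prop:typical}, $\nu$ is carried by smooth points.

Choose smooth convex functions $\zeta_\ep>\zeta$ converging to $\zeta$. In the coordinates defined by $\zeta_\ep$, the measure $J_\ep^{-1}A$ is curl-free in $b$, by \eqref{eq:A}. We have $J_\ep\to J$ boundedly at lines with smooth backward endpoint. Hence $J^{-1}A$ is curl-free in $b$, and disintegration gives (a).

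For smooth $\eta$, the Busemann function
\[
\beta(\eta,x)=\lim_{z\to\eta}\big(d(z,x)-d(z,o)\big)
\]
exists. Indeed, the rays $[x\eta)$ and $[o\eta)$ are asymptotic. So for $z$ near $\eta$ we can choose $x_1\in[zx]$ and $o_1\in[zo]$ which are as close to each other as we like and which converge in $\Om$ as $z\to\eta$. By cocompactness $d$ is uniformly continuous, so $d(z,x)-d(z,o)$ differs arbitrarily little from $d(x_1,x)-d(o_1,o)$. Since the limit exists for unrestricted approach, $\beta$ is continuous in $\eta$ on the set of smooth points.

Now let $x$ range over a disk in $\Om\cap\{t=t_1\}$, and use $(y,x)$ as coordinates on lines. Differentiating \eqref{eq:first} along the graph of $\zeta_\ep$ and passing to the limit gives
\begin{equation}\label{eq:BV}
\bd_{y_j}\bd_{x_i}\beta=-c\sum_lA_{il}\,(\delta_{lj}-b_l\,\bd_j\zeta),
\end{equation}
where $c$ is a scalar function locally bounded above and below. The matrix $I-b\otimes\nabla\zeta$ has determinant $J>0$. So the functions $g(y)=\int\beta(y,x)\,\bd_i\chi(x)\,dx$ have bounded variation, and as $\chi$ runs over a countable dense set of test functions, their derivatives generate the class $\nu$.

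Each $g$ is approximately continuous $\HH^{m-1}$-almost everywhere, so $Dg$ has no jump part. Its other parts vanish on sets of $\sigma$-finite $\HH^{m-1}$-measure \cite[Proposition 3.92]{AFP}. This proves (b).

Alberti's theorem \cite{Alb} states that the singular part of the derivative of a vector-valued BV function has rank one almost everywhere. Thus at $\nu_s$-almost every $y$, all the covectors $dDg/d\nu$ are multiples of a single $k\ne0$. By \eqref{eq:BV} and the symmetry of $A$, the measure $\Hess u_y$ is a scalar measure times the square of
\[
k+\frac{k\cdot b}{J}\nabla\zeta=J\,\nabla_b\Big(\frac{k\cdot b}{J}\Big).
\]
So in the normalization $f=1$ the Hessian is a multiple of $ds^2$, where $s=k\cdot b/J$ is an affine coordinate. This proves (c).
\end{proof}

In the situation of (c), the second derivative of $u_y$ in $s$ is a nonzero Radon measure $\kappa_\eta$ on the pencil of hyperplanes $\{s=\text{const}\}$, which is an affine line. By uniqueness of disintegration, the pencil and the ray $\R_{>0}\kappa_\eta$ depend $\Gam$-equivariantly on $\eta$. Note that $A_s$ has rank one, and that its kernel at a line determines the hyperplane of the pencil containing that line.

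\subsection{An invariant measure}
Let $K_x=(\Om-x)^\circ$ be the polar body. Up to translation it is the dual unit ball of $D^+$ at $x$.

\begin{proposition}\label{prop:mu}
There is a $\Gam$-invariant Radon measure $\mu$ on lines with the following two descriptions.
\begin{enumerate}[(a)]
\item Let $g_y(b)$ be the reciprocal of the $t$-length of the chord $(y,b)$. Then
\[
\mu=J\int\mathsf D(\Hess u_y,\Hess g_y,\dots,\Hess g_y)\,d\nu(y).
\]
\item There are a measure $\sigma$ on $\Om$ and compact convex sets $B_x$ such that the length element of $d$ is $h_{B_x}(v)\,d\sigma(x)$, where $h_{B_x}$ is the support function. The product of $\mu$ with Hilbert length is
\[
F_\Om(x,v)\,\mathsf S(B_x,K_x,\dots,K_x;dv)\,d\sigma(x),
\]
where $F_\Om$ is the Hilbert norm.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Om_j\supset\overline\Om$ be smooth strictly convex domains decreasing to $\Om$. Let $A^j$ be the tensors of their Funk metrics, and put $\mu_j=\mathsf D(A,A^j,\dots,A^j)$. Evaluate $A^j$ by \eqref{eq:A} at the point $\eta\in\Om_j$. By \eqref{eq:CLN} and weak continuity, $\mu_j$ converges to the Radon measure in (a).

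In the coordinate $v=(1,b)$, the mixed area measure of smooth bodies is the mixed discriminant of the Hessians of their support functions. Since $dx=dt\,da$, equation \eqref{eq:A} gives the formula of (b) for $\mu_j$ when $d$ is smooth, with $(\Om_j-x)^\circ$ in place of $K_x$.

For general $d$, the length elements $F(x,v)\,dx$ of the smoothings have locally bounded mass, because their integrals along segments are bounded. A weak limit is sublinear in $v$, so it has the form $h_{B_x}(v)\,d\sigma(x)$. The measure $\mathsf S$ is continuous and is linear in its first argument, so the formula passes to this limit and then to the limit in $j$. The resulting expression is unchanged by translating $K_x$, and therefore does not depend on the chart. Hence $\mu$ is $\Gam$-invariant.
\end{proof}

\section{Drift along hyperplanes}\label{sec:drift}

The goal of this section is the following statement.

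\begin{theorem}\label{thm:lebesgue}
For $\nu_s$-almost every $\eta$, the measure $\kappa_\eta$ is a multiple of Lebesgue measure.
\end{theorem}

\subsection{Leaves and marked points}
A \emph{leaf} is a pair $(\eta,H)$, where $\eta$ is smooth and $H$ is a cooriented hyperplane through $\eta$ meeting $\Om$. We represent it by a triple $(\eta,f,\phi)$ with $H=\ker\phi$, and work in the chart of Section \ref{sec:chart}.

The lines of $H$ leaving $\eta$ are identified with their endpoints $\xi$, which form the graph of a convex function on $\R^{m-1}$. Let $\lambda$ be the Monge--Amp\`ere measure of this function, that is, the image of Lebesgue measure on slopes under the map to points of contact. It depends weakly continuously on the triple. Its support contains every exposed point $\xi$ of $\overline\Om\cap H$ with $f(\xi)>0$, since nearby slopes have nearby points of contact. Let $W\subset H\cap\ker f$ be the direction space of the affine span of $\supp\lambda$.

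By Propositions \ref{prop:structure} and \ref{prop:mu}, the part $\mu_s$ of $\mu$ over $\nu_s$ is, with a suitable normalization of $\kappa_\eta$,
\[
\mu_s=\iint\lambda_{\eta,H}\,d\kappa_\eta(H)\,d\nu_s(\eta).
\]
A \emph{marked point} is a triple $q=(z,\eta,H)$ with $(\eta,H)$ a leaf and $z\in H\cap\Om$. We give marked points the flow-invariant measure $\mu_s\times\text{length}$, weighting the two coorientations equally. It is finite modulo $\Gam$.

The \emph{shadow} $\Sh_R(z)$ is the set of lines of the leaf which meet $B(z,R)$. Rescaling the three members of the triple multiplies $\lambda$ by a monomial in the three factors. Define $w(z)>0$ so that $\lambda/w(z)$ is the measure of the triple normalized to have norm one at $\hat z$. The weight $w(z)$ changes by a bounded factor when $z$ moves a bounded distance, or when the norms of the triple at $z$ change by bounded factors. By cocompactness and the local bound on slopes of a convex function,
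\begin{equation}\label{eq:upper}
\lambda(\Sh_R(z))\le C_R\,w(z).
\end{equation}

The \emph{width} at $z$ is $r(z)=\max_{\M(z)}\phi$. On each vertical ray it is concave and unbounded, hence strictly increasing. We write $q(\xi,r)$ for the marked point above $\xi$ of width $r$. Let $\kappa_q$ be the image of $\kappa_\eta$ under the coordinate $s_q=\phi/(r(z)f)$, normalized by $\int\max(1-|s|,0)\,d\kappa_q=1$. The map $q\mapsto\kappa_q$ is $\Gam$-invariant, and \emph{$\kappa_{q(\xi,r)}$ does not depend on $\xi$}.

Finally, let $\theta(\eta)$ be the lower limit, as $h\to\infty$, of the logarithm of the inradius of $\M(\xi+h\eta)$ divided by $\log h$. It does not depend on $\xi$, and it is $\Gam$-invariant.

\begin{lemma}\label{lem:ae}
For almost every marked point $q$ the following hold.
\begin{enumerate}[(a)]
\item $\theta(\eta)>0$, and $q(\xi,r)$ exists for all $r>0$.
\item If a nonzero translation preserves $\kappa_q$ up to a constant, then $\kappa_\eta$ is a multiple of Lebesgue measure.
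\item If $\eta$ is not strongly extremal, then no hyperplane in $\supp\kappa_\eta$ contains a strongly extremal point.
\end{enumerate}
\end{lemma}

\begin{proof}
As $T\to\infty$, the sets of marked points with $\M(\xi+Th(z)\eta)\supset2\M(z)$ exhaust the space. Almost every backward orbit visits one of them with positive frequency, so $\theta(\eta)>0$. Forward and backward Birkhoff averages of the cocycle $\log r$ agree, so $r\to0$ in forward time. This proves (a).

The translations in (b) form a closed subgroup of $\R$, which the flow dilates by unbounded factors. By recurrence it is $0$ or $\R$. In the second case $\kappa_q$ is proportional to $e^{cs}ds$, and recurrence forces $c=0$.

For (c), suppose that $H_0\in\supp\kappa_\eta$ contains a strongly extremal point $\xi_0\ne\eta$. Then $\xi_0\in\supp\lambda_{\eta,H_0}$, so $\lambda_{\eta,H}$ charges regular lines for all $H$ near $H_0$. For almost every such $\eta$, recurrence and Lemma \ref{lem:recurrent} show that $\eta$ is strongly extremal.
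\end{proof}

Fix $\theta\in(0,1)$. Almost every $q=(z,\eta,H)$ with $\theta(\eta)>\theta$ has the following three properties, for some constants $R<\infty$ and $c>0$ depending on $q$. Here $h=h(z)$ and $r=r(z)$.
\begin{enumerate}[(P1)]
\item $\M(\xi+th\eta)\supset c\,t^\theta\M(z)$ for all $t\ge1$.
\item For every linear functional $\psi$ there are sets $E^\pm\subset\Sh_R(z)\cap\supp\lambda$ with $\lambda(E^\pm)\ge c\,w(z)$ and
\[
\inf_{E^+}\psi-\sup_{E^-}\psi\ge c\max_{\M(z)\cap W}\psi .
\]
\item Every leaf $(\eta',f',\phi')$ for which $h|\eta'-\eta|_z$, $|f'-f|_z$ and $r^{-1}|\phi'-\phi|_z$ are at most $c$ satisfies
\[
\lambda'\{\xi':q'(\xi',r)\text{ lies in }B(z,1)\}\ge c\,w(z).
\]
\end{enumerate}
Property (P1) follows from the definition of $\theta(\eta)$. For (P2), take $R$ so large that $\Sh_R(z)\cap\supp\lambda$ has the same affine span as $\supp\lambda$, and use compactness of the unit sphere of $W^*$. Property (P3) holds because $\xi\in\supp\lambda$, the measure and the width vary continuously with the triple, and the width is strictly monotone on vertical rays.

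\subsection{A maximal lemma}
Let $K$ be a $\Gam$-invariant set of marked points. We call $q=(z,\eta,H)$ \emph{$(K,R,\ep)$-bad} if some $z_1\in[z\eta)$ satisfies
\[
\lambda\{\xi_2\in\Sh_R(z_1):q(\xi_2,r(z))\notin K\}>\ep\,w(z_1).
\]
Reparametrized by $\log r$, the flow preserves the measure $\mu_s\times d\log r$, which is finite modulo $\Gam$ by concavity of $r$. So along almost every line the bad values of $\log r$ have an asymptotic density, and it is the same at $+\infty$ and at $-\infty$.

\begin{lemma}\label{lem:maximal}
Fix $R$ and $\ep$. As $K$ increases to a set of full measure, the density of bad values tends to zero in measure. The same holds after restricting $\nu_s$ to a $\Gam$-invariant set.
\end{lemma}

\begin{proof}
Suppose that $\Sh_R(z)$ meets $\Sh_R(z')$ and $h(z')\le2h(z)$. Since upward translation does not increase distances, $\Sh_R(z')\subset\Sh_{R_1}(z)$ with $R_1$ depending only on $R$. Thus Vitali's covering argument applies to shadows of bounded height.

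Let $U$ be the set of lines meeting a ball $B(o,R_0)$ which contains a fundamental domain, and let $U'$ be the set of lines meeting $B(o,R_0+R)$. At first admit only witnesses $z_1$ within a fixed distance $L$ of $z$. For a line of $U$ and all small $r$, the shadow of such a witness lies in $U'$. In each leaf and for each $r$, Vitali's argument and \eqref{eq:upper} bound the union of the witnessing shadows contained in $U'$ by
\[
C_{R_1}\ep^{-1}\lambda\{\xi\in U':q(\xi,r)\notin K\}.
\]
Integrate over leaves, average over $\log r\to-\infty$, and then let $L\to\infty$. The integral over $U$ of the bad density is at most $C_{R_1}\ep^{-1}$ times the integral over $U'$ of the density of visits to the complement of $K$. The latter tends to zero.
\end{proof}

\subsection{The drift lemma}
Consider a sequence of pairs of marked points $q_j,q_j'$ in a compact set. Represent their leaves by triples of Euclidean unit vectors, and suppose that $\delta=|\eta-\eta'|\to0$ and $|\phi-\phi'|\to0$. We suppress the index $j$. By smoothness $|f-f'|\to0$ as well. Define
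\[
N(h)=\max_{\M(\xi+h\eta)\cap W}\phi',\qquad \overline N(h)=\max_{\M(\xi+h\eta)\cap H}\phi' .
\]
These numbers measure how far $H'$ tilts away from $H$ over the shadow at height $h$.

\begin{definition}\label{def:drift}
The sequence \emph{drifts} if there are $h_j\to\infty$ such that, uniformly for $h\in[h_j,h_j^{1+\theta/2}]$, we have $N(h)>0$ and
\begin{enumerate}[(D1)]
\item $|\log N|\le10\,\theta^{-1}\log h_j$ and $\phi'(\xi)=O(N)$;
\item $\delta h^{1-\theta}\to0$ and $\overline Nh^{-\theta}\to0$;
\item $\overline N\,(Nh^{-\theta})^\theta=o(N)$.
\end{enumerate}
\end{definition}

Let $\mathcal Y$ be the set of marked points for which $\kappa_\eta$ is not a multiple of Lebesgue measure. Replace the measure on $\mathcal Y$ by an equivalent finite one.

\begin{lemma}\label{lem:drift}
There are compact sets $K_0\subset\mathcal Y$ with complement of arbitrarily small measure, each with a number $\theta\in(0,1)$, such that no sequence of pairs in $K_0$ drifts.
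\end{lemma}

\begin{proof}
The idea is that a drifting pair of leaves comes together at two places of the same width, with two different offsets. This forces a translation symmetry of $\kappa$.

\emph{Step 1: choice of sets.} Discard an invariant null set so that Lemma \ref{lem:ae} and the equivariance of $\kappa$ hold everywhere, and so that $\xi\in\supp\lambda$. Choose $\theta$ and a compact set $K^0\subset\mathcal Y$ of nearly full measure on which $\theta(\eta)>\theta$ and (P1) is uniform. We now choose three $\Gam$-invariant subsets of $\mathcal Y\cap\{\theta(\eta)>\theta\}$, each compact modulo $\Gam$. Each is taken so large that the stated frequency condition holds on nearly all of $K^0$, using Lemma \ref{lem:maximal} for the last two.
\begin{itemize}
\item On $K_1$, properties (P1) and (P2) hold with constants $R$ and $c_1$, and backward orbits visit $K_1$ with frequency greater than $1/2$.
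\item On $K_2$, properties (P1) and (P3) hold with a constant $c_2$, and the $(K_2,R,c_1/4)$-bad density is less than $c_0\theta/200$.
\item On $K_3$, the map $q\mapsto\kappa_q$ is continuous, by Lusin's theorem, and the $(K_3,R',\ep_3)$-bad density is less than $c_0\theta/200$.
\end{itemize}
The constant $c_0$ appears in Step 2 and depends only on $\theta$ and $c_1$. The constants $R'\ge R$ and $\ep_3\le c_1/4$ appear in Step 4 and depend only on $K^0$, $R$, $c_1$ and $c_2$. By Egorov's theorem, all these frequencies are attained uniformly on a compact set $K_0\subset K^0$ of nearly full measure. Suppose that a sequence in $K_0$ drifts.

\emph{Step 2: choice of a height and a width.} By (P1), $N$ doubles within a bounded interval of $\log h$ after each visit to $K_1$. So for large $j$ there are at least $c_0\log h_j$ heights $h\in[h_j,h_j^{1+\theta/2}]$ at which the marked point lies in $K_1$, and whose values $N(h)$ differ pairwise by a factor of at least two.

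At such a height put $z_1=\xi+h\eta$. For $\xi_2\in\Sh_R(z_1)\cap\supp\lambda$, the vector $\xi_2-\xi$ lies in $W$ and in a bounded multiple of $\M(z_1)$. By (D1) there is therefore a constant $C_1$, independent of $j$, such that
\begin{equation}\label{eq:offset}
|\phi'(\xi_2)|\le\tfrac12c_2C_1N\qquad\text{on }\Sh_R(z_1)\cap\supp\lambda .
\end{equation}
The intervals $[\log C_1N,\log2C_1N)$ are disjoint, and they lie within $11\theta^{-1}\log h_j$ of zero. Their total length exceeds the measure of the bad values in that range. Hence we can fix such an $h$ and a width $r\in[C_1N,2C_1N]$ so that $q(\xi,r)$ is not bad for $K_2$ or $K_3$, and $q'(\xi',r)$ is not bad for $K_3$. By (P1) and (D2), the widths at height $h$ in both leaves are $\gtrsim h^\theta\gg r$.

\emph{Step 3: comparison of the two leaves.} We claim that
\begin{equation}\label{eq:z1}
h|\eta'-\eta|_{z_1}\to0,\qquad |f'-f|_{z_1}\to0,\qquad \phi'=(1+o(1))\phi+\psi,
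\end{equation}
where $\psi=\phi'$ on $H$ and $|\psi|\le2\overline N$ on $\M(z_1)$.

Write $\eta'=\alpha\xi+\eta+v$, with $\alpha=f(\eta')\ge0$, $v\in\ker f$ and $|v|\lesssim\delta$. If $\alpha>0$, then $\eta'/\alpha$ is a boundary point, so $v/\alpha$ is not interior to $\M(\xi+\eta/\alpha)$. By (P1) this gives $\alpha^{1-\theta}\lesssim\delta$. Thus $h|\eta'-\eta|_{z_1}\lesssim h\alpha+\delta h^{1-\theta}\to0$, by (D2).

The set $K_1$ is compact modulo $\Gam$ and its endpoints are smooth, so $f'/f'(z_1)-f\to0$ in $|\cdot|_{z_1}$. Evaluating at $\xi$, where $f'(\xi)\to1$, gives $f'(z_1)\to1$.

For the last claim, define $\psi$ to equal $\phi'$ on $H$ and to vanish at a point of $\M(z_1)$ where $\phi$ is maximal. Then $|\psi|\le2\overline N$ on $\M(z_1)$, and $\phi'-\psi$ is a multiple of $\phi$. On unit vectors of $\ker f$ we have $\psi=O(\overline Nh^{-\theta})\to0$, so this multiple tends to one. This proves \eqref{eq:z1}.

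Now let $\xi_2\in\Sh_R(z_1)\cap\supp\lambda$, and suppose that $q_2=q(\xi_2,r)$, with footpoint $z_2$, lies in $K_2$. Let $p\in B(z_1,R)$ lie above $\xi_2$. By concavity of the width, $h(z_2)/h(p)\le r/r(p)\lesssim Nh^{-\theta}$. Property (P1) at $q_2$ then puts $\M(z_2)$ inside $O((Nh^{-\theta})^\theta)\M(z_1)$. So $\psi=o(r)$ on $\M(z_2)$, by (D3).

In the order defined by $C$ we have $(h(z_2)/h)\,z_1\lesssim z_2\lesssim z_1$. The first inequality transfers the estimate for $\eta'$ from $z_1$ to $z_2$. The second gives $f'(z_2)\to1$, and compactness of $K_2$ then controls $f'$ as before. Altogether,
\begin{equation}\label{eq:z2}
h(z_2)|\eta'-\eta|_{z_2}\to0,\quad|f'-f|_{z_2}\to0,\quad r^{-1}|\phi'-\phi-\phi'(\xi_2)f|_{z_2}\to0,
\end{equation}
uniformly in $\xi_2$. By \eqref{eq:offset}, property (P3) at $q_2$ applies to the primed leaf.

\emph{Step 4: matching good points.} Let $E$ be either of the sets $E^\pm$ given by (P2) at $z_1$ for the functional $\phi'$. By Step 2, the points $\xi_2\in E$ with $q(\xi_2,r)\in K_2\cap K_3$ have measure at least $c_1w(z_1)/2$. Among their footpoints choose a maximal 2-separated set $Z$. By \eqref{eq:upper},
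\[
\sum_{z_2\in Z}w(z_2)\gtrsim c_1w(z_1).
\]
By (P3), the set of $\xi_2'$ for which $q'(\xi_2',r)$ lies within distance one of $Z$ has $\lambda'$-measure $\gtrsim c_1c_2w(z_1)$.

Put $z_1'=\xi'+h\eta'$. By \eqref{eq:z1} and the nonexpansion of upward translations, $z_1'$ is a bounded distance from $z_1$, we have $w'(z_1')\asymp w(z_1)$, and all these $\xi_2'$ lie in $\Sh_{R'}(z_1')$. The bounds, including $R'$, depend only on $K^0$ and $R$. If $\ep_3$ was chosen small enough, then one of these marked points lies in $K_3$, because $q'(\xi',r)$ is not bad.

We have found, for each sign, points $q^\pm=q(\xi^\pm,r)$ with $\xi^\pm\in E^\pm$, and points $q'^\pm$ of width $r$ in the primed leaf. All four lie in $K_3$, and $q'^\pm$ is within distance one of $q^\pm$.

\emph{Step 5: the limit.} Translate each pair into a compact set by $\Gam$, and pass to limits $p^\pm,p'^\pm\in K_3$. We may assume that $\phi'(\xi^\pm)/r\to\tau^\pm$. By (P2), $\tau^+-\tau^-\ge c_1/(2C_1)>0$.

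By \eqref{eq:z2}, the points $p^\pm$ and $p'^\pm$ have the same backward endpoint, and $s_{p'^\pm}=s_{p^\pm}+\tau^\pm$. So $\kappa_{p'^\pm}$ is proportional to the translate of $\kappa_{p^\pm}$ by $\tau^\pm$. On the other hand $\kappa_{q^+}=\kappa_{q^-}$ and $\kappa_{q'^+}=\kappa_{q'^-}$, and these equalities pass to the limit by continuity on $K_3$. Therefore translation by $\tau^+-\tau^-$ preserves $\kappa_{p^+}$ up to a constant. Since $p^+\in\mathcal Y$, this contradicts Lemma \ref{lem:ae}(b).
\end{proof}

\subsection{Existence of drifting pairs}

\begin{proof}[Proof of Theorem \ref{thm:lebesgue}]
Suppose that $\mathcal Y$ has positive measure. We produce a drifting sequence in one of the sets $K_0$ of Lemma \ref{lem:drift}.

\emph{Case 1: $\nu_s$-almost every $\eta$ is strongly extremal.} We may assume that this holds throughout $K_0$. Such a point $\eta$ is a limit of other exposed points of $\overline\Om\cap H$, and $f>0$ at all of those. So $W=H\cap\ker f$ and $N=\overline N$.

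We claim that there are $q_j,q_j'\in K_0$, converging to one point, with $\delta>0$ and $|\phi'(\eta)|\gtrsim\delta$. Suppose not, and let $(\eta_0,f_0,\phi_0)$ represent a point of $K_0$. For pairs in $K_0$ tending to this point we would have $\phi_0(\eta-\eta')=o(\delta)$. Also $f_0(\eta-\eta')=o(\delta)$, because $\eta_0$ is smooth. So the backward endpoints of a neighborhood in $K_0$ would embed bi-Lipschitzly in $\R^{m-1}$. By Proposition \ref{prop:structure}(b), $K_0$ would be null. This proves the claim.

Since $h\eta\in\M(\xi+h\eta)$, we have $N(h)\gtrsim\delta h$. Also $N(h)\to0$ as $j\to\infty$ for each fixed $h$. So there are $h_j\to\infty$ with $N(h_j)=1$. On $[h_j,h_j^{1+\theta/2}]$, concavity gives $1\le N\le h_j^{\theta/2}$. Hence $\delta h^{1-\theta}\lesssim Nh^{-\theta}\to0$. Since $\phi'(\xi)\to0$, the sequence drifts.

\emph{Case 2: the points which are not strongly extremal have positive $\nu_s$-measure.} Call a hyperplane \emph{singular} if it contains no strongly extremal point. By Lemma \ref{lem:ae}(c), the part of $A_s$ over these points is exactly the part whose hyperplane $H$ is singular, and the corresponding marked points lie in $\mathcal Y$. We work with this part. Write $\bd H=H\cap\bd\Om$. The distribution of $H$ has no atoms, by Proposition \ref{prop:structure}(b).

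We first show that, given $H$, the distribution of $\eta$ is equivalent to Lebesgue measure on $\bd H$. The forward endpoints of lines in singular hyperplanes lie in a Lebesgue null set, by Proposition \ref{prop:typical}. So Proposition \ref{prop:structure}(c) applies at both ends, using the metric $d(y,x)$ for the forward end. Thus the conditional measure of $\tr A$ on the lines of $H$ has conditionals in the Lebesgue class, both on the lines leaving a given $\eta$ and on the lines arriving at a given $\xi$. Its two marginals are therefore equivalent to Lebesgue measure on sets $S^-,S^+\subset\bd H$, and for Lebesgue almost every line of $H$ we have $\eta\in S^-$ if and only if $\xi\in S^+$. The space of lines of $H$ is connected and is open in $\bd H\times\bd H$, so $S^-$ has full measure.

Next we show that for almost every $H$, no nonzero $\psi\in H^*$ vanishes on $W$ for almost every $\eta\in\bd H$. Suppose that $\psi$ does. Then for almost every $\eta$, the ratio $\psi/f$ is constant on the exposed points where $f>0$. Choose a basis $\xi_1,\dots,\xi_n$ of $H$ consisting of exposed points. After reordering and changing the sign of $\psi$, we have $\psi(\xi_1)>0$. For $\eta$ in the open set visible from $\xi_1$, normalize $f(\xi_1)=\psi(\xi_1)$. Then $f(\xi_i)\in\{0,\psi(\xi_i)\}$ for all $i$, so $f|_H$ takes only finitely many values. Hence a set of $\eta$ of positive measure lies in the interior of a codimension one face of $\overline\Om\cap H$.

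As $z$ tends to such an $\eta$ along a line, the section pointed at $z$ converges to a cone: rescale the chart at $\eta$ by $1/h(z)$. By backward recurrence, $H$ itself is conical. By Proposition \ref{prop:cones} and the absence of atoms, this happens only for a null set of $H$.

By compactness of the unit sphere of $H^*$, there are now a constant $c>0$ and a positive measure set of hyperplanes, all meeting a fixed compact subset of $\Om$, with the following property. For every $\psi\in H^*$, the inequality $\|\psi|_W\|\ge c\|\psi\|$ holds on a set of $\eta\in\bd H$ of Lebesgue measure at least $c$. Take $K_0$ so large that, for a positive measure subset of these hyperplanes, the leaf $(\eta,H)$ has a marked point in $K_0$ for all $\eta$ outside a set of Lebesgue measure much smaller than $c$.

This subset contains distinct hyperplanes $H,H'$ with $\ep=|\phi-\phi'|\to0$. A small rotation followed by radial projection gives a uniformly bi-Lipschitz map $\bd H\to\bd H'$ which moves points by $O(\ep)$. So we can choose $q,q'\in K_0$, with hyperplanes $H$ and $H'$, such that $\delta=O(\ep)$ and $\|\phi'|_W\|\gtrsim\ep$. Then $\phi'(\xi)=O(\ep)$, and $\ep\lesssim N\le\overline N\lesssim\ep h$ for $h\ge1$.

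Take $h_j=\ep^{-\theta/6}$. In the range of Definition \ref{def:drift} we have $h\le\ep^{-\theta/4}$, which gives (D1) and (D2). Condition (D3) follows from $h(\ep h)^\theta\le\ep^{\theta/2}$. So this sequence drifts too.
\end{proof}

\section{Densities are unique}\label{sec:unique}

\subsection{Densities}
By Theorem \ref{thm:lebesgue}, the tensor $A_s$ is \emph{quadratic}, meaning that it has the form
\begin{equation}\label{eq:quadratic}
J\,\Hess_b\Big(\frac{q_y(b)}{J}\Big)\,db\,d\nu(y)
\end{equation}
with each $q_y$ a positive semidefinite quadratic form.

The tensor $A^-$ is also quadratic, with $q_y\,d\nu=\frac12\Hess\zeta$. Indeed, if $\zeta$ is smooth, then up to a closed term the Lagrangian of $D^-$ at the point $(\zeta(y)+\ep,y)$ is
\[
\frac J\ep+\frac{\Hess\zeta(b,b)}{2J}+o(1),
\]
and \eqref{eq:A} applies. The general case follows by approximation. The gradients converge at smooth points, and these carry $\Hess\zeta$ by Proposition \ref{prop:typical}.

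In particular, under a change of chart, the measure $q_y\,d\nu$ in \eqref{eq:quadratic} transforms like the second fundamental form times area. Represent $\eta$ and $f$ by Euclidean unit vectors, and pull back forms on the tangent space $\ker f/\eta$ to $\Lambda^2V$ by $v\wedge v'\mapsto f(v)v'-f(v')v$. A $\Gam$-invariant quadratic tensor then becomes a density in the following sense, with exponents depending only on $n$.

\begin{definition}
Let $E$ be $\R$ or $\Lambda^2V$. A \emph{density} of type $(E,p,p')$ is a finite nonatomic measure $Q$, carried by smooth extremal points and with values in the positive semidefinite forms on $E$, such that
\[
Q(\gam U)(\gam v)=\int_U|\gam\eta|^p\,|f\circ\gam^{-1}|^{p'}\,dQ(\eta)(v)
\]
for all $\gam\in\Gam$, all $v\in E$ and all Borel sets $U\subset\bd\Om$.
\end{definition}

The measures coming from $A_s$ and $A^-$ have no atoms, by Proposition \ref{prop:structure}(b). They are carried by strongly extremal points. For singular parts this follows from Theorem \ref{thm:lebesgue} and Lemma \ref{lem:ae}(c), applied to $d$ and to $D^-$. For absolutely continuous parts it follows from Proposition \ref{prop:typical}. Lebesgue measure on $\bd\Om$ is a density with $E=\R$.

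\subsection{The Shadow Lemma}
Fix $o\in\Om$ and $R$ greater than the diameter of $M$. Let $\Sh_\gam$ be the set of endpoints of rays from $o$ which meet $B(\gam o,R)$.

\begin{lemma}\label{lem:shadow}
Let $Q$ and $Q'\ne0$ be densities of the same type. There is a constant $C_0$ such that $Q(\Sh_\gam)\le C_0Q'(\Sh_\gam)$, as quadratic forms, for all $\gam\in\Gam$.
\end{lemma}

\begin{proof}
The kernel of $Q'(\bd\Om)$ is $\Gam$-invariant, so it is zero by Theorem \ref{thm:known}(c). Since there are no atoms, $Q'$ remains definite on the complement of a small ball about any point. By Theorem \ref{thm:known}(a) and (b), such a complement can be moved into any nonempty open set. Hence $Q'$ is definite on every nonempty open set.

The set $U_\gam=\gam^{-1}\Sh_\gam$ is the shadow of $B(o,R)$ seen from $\gam^{-1}o$. By compactness of $\overline\Om$, it contains one of finitely many fixed nonempty open sets. So $Q(U_\gam)\lesssim Q'(U_\gam)$, uniformly in $\gam$.

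It remains to see that the factor in the transformation rule has bounded distortion on $U_\gam$. Let $\gam$ be large, let $\eta\in U_\gam$, and let $e$ be the unit vector along $\gam^{-1}o$. Some unit vector $x=\alpha e+\alpha'\eta$ lies over $B(o,R)$, and $\alpha,\alpha'\asymp1$ because $x$ is uniformly interior. We have $|\gam x|\asymp\|\gam\|$ and $|\gam e|\lesssim1$, so $|\gam\eta|\asymp\|\gam\|$. Also
\[
|f\circ\gam^{-1}|\asymp f(\gam^{-1}o)=|\gam^{-1}o|\,f(x)/\alpha\asymp|\gam^{-1}o| .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:unique}
Densities of the same type are proportional.
\end{proposition}

\begin{proof}
Let $Q'\ne0$. For each $t$, the shadows $\Sh_\gam$ with $|d_\Om(o,\gam o)-t|\le R$ cover $\bd\Om$ with multiplicity bounded independently of $t$. Let $K$ be a compact set of extremal points, and let $U\supset K$ be open. For large $t$, every such shadow which meets $K$ lies in $U$, since otherwise a limit would give a point of $K$ with a nontrivial open face. So Lemma \ref{lem:shadow} gives $Q(K)\lesssim Q'(U)$, and by regularity $Q\lesssim Q'$.

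Let $c\ge0$ be maximal with $Q-cQ'\ge0$. If this difference were nonzero, it would be a density and would dominate a positive multiple of $Q'$, contradicting maximality.
\end{proof}

Applying this to $A_s$ and $A^-$, and to the restriction of Lebesgue measure to an invariant set, gives the following.

\begin{corollary}\label{cor:singular}
We have $A_s=bA^-$ for some $b\ge0$. The action of $\Gam$ on $\bd\Om$ is ergodic for Lebesgue measure.
\end{corollary}

\subsection{The Hopf argument}
We need Bol's description of equality in Minkowski's quadratic inequality, in the form given in \cite[Theorem 2.2]{SvH}. Let $K\subset\R^n$ be a convex body with interior, and let $B$ be compact and convex. If
\[
\mathsf V(B,K,\dots,K)^2=\mathsf V(B,B,K,\dots,K)\,\mathrm{vol}(K),
\]
then there are $a\ge0$ and $v\in\R^n$ such that $B$ and $aK+v$ have the same support function at all 1-extreme normals of $K$. These include the normals which span an extreme ray of a normal cone.

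\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Take $b$ from Corollary \ref{cor:singular}. By cocompactness there is $c>0$ with $cD^+\ge bD^-$. The tensor of $d'=d-bD^-+cD^+$ is $A'=(A-A_s)+cA^+\ge0$, so $d'$ is a projective metric by Lemma \ref{lem:tensor}.

The tensor $A^+$ has the form \eqref{eq:quadratic} with respect to forward endpoints, so its backward endpoint is distributed absolutely continuously. Hence the same is true of $A'$. By Proposition \ref{prop:mu}(a), it is also true of the invariant measures $\mu'$ and $\mu^+$ attached to $d'$ and $D^+$.

Rays ending at the same smooth point are asymptotic. So the backward Birkhoff average of a continuous function on $T^1M$ depends only on $\eta$, and it is a $\Gam$-invariant function of $\eta$. By Corollary \ref{cor:singular} it equals a single constant almost everywhere for both $\mu'$ and $\mu^+$. It follows that $\mu'=a'\mu^+$ for a constant $a'$.

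By Proposition \ref{prop:mu}(b), applied to $d'$, this says that
\[
\mathsf S(B_x,K_x,\dots,K_x;\cdot)\,d\sigma(x)=a'\,\mathsf S(K_x,\dots,K_x;\cdot)\,dx .
\]
On the singular part of $\sigma$ we get $\mathsf V(B_x,K_x,\dots,K_x)=0$, so $B_x$ is a point. Elsewhere we may take $d\sigma=dx$. Integrating the support functions of $K_x$ and of $B_x$ then gives
\[
\mathsf V(B_x,K_x,\dots,K_x)=a'\,\mathrm{vol}(K_x),\qquad
\mathsf V(B_x,B_x,K_x,\dots,K_x)=a'^2\,\mathrm{vol}(K_x).
\]
This is the case of equality. The normal cones of $K_x$ are cones over faces of $\overline\Om-x$, so the directions from $x$ to extremal points are extreme normals of $K_x$. They are dense by Theorem \ref{thm:known}. Hence $B_x$ is a translate of $a'K_x$ for almost every $x$.

The length elements of $d'$ and $a'D^+$ thus differ by a term linear in $v$, and $A'=a'A^+$ by \eqref{eq:A}. So $A=(a'-c)A^++bA^-$, and $a'-c\ge0$ because $A-A_s\ge0$. Lemma \ref{lem:tensor} completes the proof.
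\end{proof}

\section{Symmetric cones}\label{sec:higher}

In this section $V$ is a simple Euclidean Jordan algebra of rank $r\ge3$, and $C$ is its positive cone \cite{FK}. We may assume that $\Gam$ is a cocompact lattice in the connected simple Lie group $G$ of automorphisms of $\Om$. A Jordan frame spans a simplex $\Delta=\{e^u:u\in\mathfrak a\}$, where $\mathfrak a=\{u\in\R^r:\sum u_i=0\}$. The translates $g\Delta$ are the \emph{flats}, and any two points lie in a flat. The number $D_k(e^u,e^v)$ is the sum of the $k$ largest coordinates of $u-v$.

\begin{lemma}\label{lem:invariant}
Every $G$-invariant projective metric is $\sum c_kD_k$ with $c_k\ge0$.
\end{lemma}

\begin{proof}
On $\Delta$ the metric has the form $N(u-v)$, where $N$ is continuous, subadditive and invariant under permutations. The function $N_0(u)=\sup_{\ep>0}N(\ep u)/\ep$ is lower semicontinuous. It is also the limit of $N(\ep u)/\ep$ as $\ep\to0$, so it is sublinear. Let $e^{u(t)}$ parametrize a straight segment from $e^v$ to $e^u$. Fine subdivision, Fatou's lemma and Jensen's inequality give
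\[
N(u-v)\ge\int N_0(\dot u)\,dt\ge N_0(u-v)\ge N(u-v).
\]
So $N$ is sublinear, and it is linear on the cone spanned by the velocities of any straight segment.

The segment with coordinates $t+L^i$ has logarithmic velocity $1/(t+L^i)$, modulo constants. At $t=L^{k+1/2}$ its direction tends to $(1,\dots,1,0,\dots,0)$, with $k$ ones, as $L\to\infty$. Hence $N$ is linear on a Weyl chamber, and the metric is $\sum c_kD_k$. Convexity across the walls gives $c_k\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $\bar d(x,y)$ be the mean of $d(gx,gy)$ over $g\in\Gam\backslash G$. By Lemma \ref{lem:invariant} it suffices to show that $d-\bar d$ is a closed term.

Write $d^g(u,v)=d(ge^u,ge^v)$, and order $\mathfrak a$ by a closed Weyl chamber $\mathfrak c$. For $u\ge v\ge w$, the defect $d^g(u,v)+d^g(v,w)-d^g(u,w)$ is nonnegative and continuous in $g$. Its mean is zero by Lemma \ref{lem:invariant}, so it vanishes. Therefore
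\[
\beta_{\mathfrak c}(g;u,v)=d^g(u,w)-d^g(v,w),\qquad w\le u,\ w\le v,
\]
does not depend on $w$, and is a continuous additive cocycle in $(u,v)$.

Let $\mathfrak c$ and $\mathfrak c'$ be adjacent across a wall $\ker\alpha$. The cocycle $\beta_{\mathfrak c}-\beta_{\mathfrak c'}$ vanishes when $u-v\in\mathfrak c\cap\mathfrak c'$, and hence whenever $u-v\in\ker\alpha$. For fixed $u$ and $v$ it is thus a function on $\Gam\backslash G$ invariant under $\exp(\ker\alpha)$. This group is noncompact because $r\ge3$, so it acts ergodically by Moore's theorem \cite{Moo}. The function therefore equals its mean, which is the corresponding quantity for $\bar d$. It follows that for $e=d-\bar d$ the cocycles of all the chambers coincide. In other words, $e$ is an additive cocycle on each flat.

Average $d$ against a smooth bump function on $G$. Then $e(ge^u,ge^v)$ is smooth in $g$. The cocycle identity, integrated in $v$ against a bump function, shows that it is smooth in $(g,u,v)$. Its derivative on the diagonal is a continuous function $F$ on $T\Om$ which is linear on the tangent space of each flat.

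At the unit of $V$, regard $F$ as a function on $V$ which is linear on the span of every Jordan frame. After adding a multiple of the trace, it is a nonnegative orthogonally additive function on idempotents. Gleason's theorem for Jordan algebras \cite{BW} states that on a simple algebra of rank at least three, such a function is the restriction of a linear functional. So $F$ is linear at the unit, and by homogeneity at every point.

Thus the averaged metric differs from $\bar d$ by the integral of a 1-form along segments. The two metrics have the same Crofton tensor by \eqref{eq:A}, so they differ by a closed term by Lemma \ref{lem:tensor}, whose proof holds in any rank. Letting the bump function shrink to the identity proves the theorem.
\end{proof}

\end{document}
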